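\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,framed}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\Dv}{\mathrm{D}_v}

\begin{document}
\title[Stationary Homogeneous Euler Flows]{Rigidity of Stationary Homogeneous Incompressible Euler Flows in Three-Dimensional Space and Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

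\begin{abstract}
We classify the stationary solutions of the three-dimensional incompressible Euler equations that are homogeneous of degree $-\alpha$, $0<\alpha\le2$, and locally Lipschitz away from the origin. No symmetry is assumed. The flow vanishes if $\alpha<2$, and it is a point source or sink if $\alpha=2$. The upper bound $2$ is sharp, and the range contains the Onsager-critical value $\alpha=2/3$. We also show that, in the same range, $C^2$ homogeneous flows in any cone with smooth simply connected cross-section are irrotational. The trace of a homogeneous flow on the unit sphere is a two-dimensional Euler flow with mass-addition. We decompose it into transport equations and a second-order elliptic equation for the pressure. The latter obeys a minimum principle, which extends across the points where ellipticity degenerates when $0<\alpha<2$.
\end{abstract}

\maketitle
\tableofcontents

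\section{Introduction}\label{sec1}

This paper deals with stationary flows of an ideal incompressible fluid in $\R^3$ that look the same at every scale. Such flows are the natural models for an isolated singularity, and for a far field that decays like a power. The governing equations are
\begin{equation}\label{euler}
\di(\bu\otimes\bu)+\grad P=\mathbf 0,\qquad \di\bu=0,
\end{equation}
where $\bu$ is the velocity and $P$ the pressure. A solution is called \emph{homogeneous} of degree $-\alpha$ if
\begin{equation}\label{hom}
\bu(\lambda\bx)=\lambda^{-\alpha}\bu(\bx),\qquad P(\lambda\bx)=\lambda^{-2\alpha}P(\bx)\qquad\text{for all }\lambda>0.
\end{equation}
For $\alpha>0$ it is singular at the origin and decays at infinity. When $\alpha=2/3$, the flux of energy through spheres about the origin is invariant under scaling. This is the critical case for Onsager's theory of anomalous dissipation at a point.

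The fluid occupies a cone
\[
\mathcal C=\{rn:\ r>0,\ n\in\Omega\},
\]
where the cross-section $\Omega$ is either the unit sphere $\Sp$, so that $\mathcal C=\R^3\setminus\{0\}$, or a domain in $\Sp$ bounded by one smooth simple closed curve. In the second case, with $\nu$ the outer unit normal, we impose the slip condition
\begin{equation}\label{slip}
\bu\cdot\nu=0\qquad\text{on }\p\mathcal C\setminus\{0\}.
\end{equation}

\begin{framed}
\underline{Problem I}: For which $\alpha>0$ does \eqref{euler}--\eqref{hom} have a nonzero solution in $\R^3\setminus\{0\}$, and for which $\alpha>0$ can such a solution carry vorticity?
\end{framed}

The systematic study of this problem was begun by Shvydkoy \cite{Shv}. Nonzero irrotational solutions exist exactly for the integers $\alpha\ne1$. Shvydkoy proved that there is no nonzero $C^1$ solution for $\alpha=1$, and that the energy flux of any solution with $\alpha=2/3$ vanishes. For $0\le\alpha\le2$ he excluded rotational solutions that are axisymmetric or Beltrami; see \cite{Abe} for the regularity needed in each case. Abe \cite{Abe} then constructed rotational axisymmetric $C^1$ solutions for every $\alpha>2$. As far as we know, for general flows the problem has remained open for each $\alpha\in(0,1)\cup(1,2]$. We settle all of these cases.

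\begin{theorem}[Main theorem]\label{main}
Let $(\bu,P)$ be a locally Lipschitz solution of \eqref{euler}--\eqref{hom} in $\R^3\setminus\{0\}$.
\begin{itemize}
\item[i)] If $0<\alpha<2$, then $\bu\equiv\mathbf0$ and $P\equiv0$.
\item[ii)] If $\alpha=2$, then $\bu=a\bx/|\bx|^3$ for a constant $a\in\R$.
\item[iii)] If $\alpha=0$, and $\bu$ either has no zeros or is real analytic in $\R^3\setminus\{0\}$, then $\bu$ is constant.
\end{itemize}
\end{theorem}

Together with \cite{Abe}, this answers Problem I: nonzero solutions exist if and only if $\alpha\ge2$, and rotational ones if and only if $\alpha>2$. Vorticity is also excluded in the presence of a wall, which need not be convex or symmetric.

\begin{theorem}\label{cone}
Let $\Omega$ be as above and $0<\alpha\le2$. Let $(\bu,P)$ solve \eqref{euler}--\eqref{slip}. Suppose that on $\overline{\mathcal C}\setminus\{0\}$ it is of class $C^1$ if $\alpha\le1$, and of class $C^2$ if $\alpha>1$. Then $\curl\bu=\mathbf0$ and $P=-|\bu|^2/2$. More precisely:
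\begin{itemize}
\item[i)] if $0<\alpha<1$, then $\bu=\grad(r^{1-\alpha}Y(n))$, where $Y$ is zero or a Neumann eigenfunction of $-\Delta_{\Sp}$ in $\Omega$ with eigenvalue $(1-\alpha)(2-\alpha)$;
\item[ii)] if $1\le\alpha<2$, then $\bu\equiv\mathbf0$;
\item[iii)] if $\alpha=2$, then $\bu=a\bx/|\bx|^3$ for a constant $a\in\R$.
\end{itemize}
\end{theorem}

The main theorem also restricts the far field of flows that are not homogeneous.

\begin{corollary}\label{far}
Let $(\mathbf U,\Pi)$ be a classical solution of
\[
-\mu\Delta\mathbf U+\di(\mathbf U\otimes\mathbf U)+\grad\Pi=\mathbf0,\qquad\di\mathbf U=0
\]
outside a ball of $\R^3$. Assume that $\mu=0$ and $0<\alpha<2$, or that $\mu>0$ and $0<\alpha<1$. If $\lambda^\alpha\mathbf U(\lambda\bx)$ converges in $L^2_{\rm loc}(\R^3\setminus\{0\})$ to a locally Lipschitz field as $\lambda\to\infty$, then the limit is zero.
\end{corollary}

\begin{remark}
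Theorem \ref{cone} fails for doubly connected cross-sections; see \eqref{swirl}. Theorem \ref{main} fails if \eqref{hom} is required only for $\lambda=2$. Indeed, Gavrilov \cite{Gav} found smooth compactly supported solutions of \eqref{euler}. If $\bu_0$ is one of them, supported in a ball inside $\{1<|\bx|<2\}$, then $\sum_{j\in\mathbb Z}2^{j\alpha}\bu_0(2^j\bx)$ is again a solution. We do not know whether the extra hypothesis in Theorem \ref{main} iii) can be removed, and we make no claim for $\alpha<0$. \qed
\end{remark}

The difficulty in Problem I is that, without symmetry, it does not reduce to ordinary differential equations. One has to treat a quasilinear system on $\Sp$ with both elliptic and hyperbolic modes, and there is no small parameter. The tangential velocity is not divergence free, so it has no stream function. It also has zeros, at which the system degenerates.

We take the viewpoint of mass-addition from the work of Gao and Yuan \cite{GY} on subsonic duct flows to which mass is added at a rate proportional to the density. They met the same loss of the stream function. Their remedy \cite[Lemma 3.1]{GY} is a decomposition that does not rely on conservation of mass. It consists of linear transport equations whose coefficients contain the rate of addition, a second-order equation for the pressure, and a first-order equation for the velocity. A homogeneous flow, restricted to the sphere, is a flow with mass-addition whose rate is proportional to the radial velocity, and our decomposition resembles theirs. Their argument is perturbative and ours is not, and our pressure equation has a different form. With a suitable weight, the terms produced by mass-addition cancel against the curvature of the sphere. What is left is the homogeneous linear equation \eqref{peq}, whose zeroth-order coefficient has the sign of $-\alpha$. A negative minimum of the pressure must therefore lie on a radial streamline, and a blow-up there gives $\alpha\le0$ or $\alpha\ge2$.

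In a general cone the minimum may lie on the wall, and we use the hyperbolic modes instead. The transport equations show that powers of the Bernoulli function turn both the velocity and the vorticity into divergence-free fields on $\Omega$. These two fields cross each other with a fixed orientation, which conflicts with the topology of $\Omega$. For $1<\alpha\le2$ one of the powers is negative. We then use an auxiliary function of one variable and show that, like the function $k$ in \cite{GY}, it is constant and vanishes at one end.

Several other ingredients have precedents. The system on the sphere and the identities \eqref{alg}--\eqref{tr} are from \cite{Shv}, where smooth flows in $\R^3\setminus\{0\}$ with vanishing Bernoulli function were also treated. The planar counterpart of our pressure equation is conjugate to the equation for the flow angle used by Hamel and Nadirashvili \cite{HN}. An extremum principle for the pressure away from stagnation points, and the growth of vorticity along streamlines that enter such points, appear in Serre's study of self-similar planar gas flows \cite{Ser}. For homogeneous Euler flows in the plane we refer to Luo and Shvydkoy \cite{LS} and to Choi and Coiculescu \cite{CC}. \v Sver\'ak \cite{Sve} proved that the nonzero Navier--Stokes flows of degree $-1$ that are smooth in $\R^3\setminus\{0\}$ are Landau's jets. These jets show that Corollary \ref{far} fails for $\mu>0$ and $\alpha=1$.

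The paper proceeds as follows. Section \ref{sec2} reduces the problem to the sphere, and Section \ref{sec3} gives the decomposition. The transport equations are studied in Section \ref{sec4}, and the pressure equation in Section \ref{sec5}. In Section \ref{sec6} we show that the Bernoulli function vanishes in the setting of Theorem \ref{cone}. The proofs are completed in Section \ref{sec7}.

\section{Homogeneous flows as flows with mass-additions on the sphere}\label{sec2}

Write $\bx=rn$ with $n\in\Sp$, and
\[
\bu=r^{-\alpha}\big(v(n)+f(n)n\big),\qquad P=r^{-2\alpha}p(n),
\]
where $v$ is tangent to $\Sp$. For objects on the sphere, $\nabla$ and $\di$ are the intrinsic operators, integrals are taken with respect to area, and $\Dv g=v\cdot\nabla g$. The equation of mass and the tangential and radial equations of momentum become
\begin{align}
&\di v=(\alpha-2)f,\label{mass}\\
&\nabla_vv+(1-\alpha)fv+\nabla p=0,\label{tan}\\
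&\Dv f=|v|^2+\alpha f^2+2\alpha p.\label{rad}
\end{align}
For Lipschitz $(v,f,p)$ they hold almost everywhere. Condition \eqref{slip} says that $v$ is tangent to $\p\Omega$. Thus $v$ is a two-dimensional flow of unit density to which mass is added at the rate $m=(\alpha-2)f$.

Let $Jw=n\times w$ be the rotation of tangent vectors by a right angle. We set
\begin{equation}\label{defs}
\begin{aligned}
&\omega\triangleq-\di(Jv),&\qquad&z\triangleq\nabla f-(1-\alpha)v,\\
&h\triangleq\tfrac12|v|^2+p,&&E\triangleq h+\tfrac12f^2.
\end{aligned}
\end{equation}
Here $\omega$ is the scalar curl of $v$, and $E$ is the trace on $\Sp$ of the Bernoulli function $|\bu|^2/2+P$. The vorticity of the three-dimensional flow is
\begin{equation}\label{curl}
\curl\bu=r^{-\alpha-1}(\omega n-Jz).
\end{equation}

We record two families of special solutions. If $\alpha\ne1$ and $z=0$, then $v=\nabla Y$ with $Y=f/(1-\alpha)$, and \eqref{mass} gives
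\begin{equation}\label{pot}
\bu=\grad(r^{1-\alpha}Y),\qquad-\Delta_{\Sp}Y=(1-\alpha)(2-\alpha)Y,\qquad\p_\nu Y|_{\p\Omega}=0.
\end{equation}
Conversely, each such $Y$ defines a potential flow with $P=-|\bu|^2/2$. The second family consists of the rotations
\begin{equation}\label{swirl}
\bu=\frac{(-x_2,x_1,0)}{(x_1^2+x_2^2)^{(\alpha+1)/2}},\qquad P=-\frac1{2\alpha(x_1^2+x_2^2)^{\alpha}},\qquad\alpha>0.
\end{equation}
They are singular on the $x_3$-axis. Between two circular cones about this axis they are smooth and satisfy \eqref{slip}, and they carry vorticity if $\alpha\neq1$.

\section{A decomposition lemma}\label{sec3}

\begin{lemma}\label{dec}
Let $\alpha\in\R$, and let $(v,f,p)$ be a Lipschitz solution of \eqref{mass}--\eqref{rad} in $\Omega$. Then, in the sense of distributions,
\begin{gather}
\nabla E=fz-\omega Jv,\qquad z\cdot v=2\alpha E,\qquad\di(Jz)=(1-\alpha)\omega,\label{alg}\\
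\Dv E=2\alpha fE,\qquad Jz\cdot\nabla E=-2\alpha\omega E,\label{tr}\\
\nabla h=\big((\alpha-1)f-\omega J\big)v.\label{heq}
\end{gather}
In the open set $\{v\ne0\}$ the pressure satisfies
\begin{equation}\label{peq}
\di\Big(\frac{\nabla p}{|v|^2}\Big)-\frac{2f}{|v|^4}\Dv p-\frac{2\alpha}{|v|^2}\,p=0.
\end{equation}
If $\alpha\ne0$, then $E=0$, that is $f^2=-2p$, at every zero of $v$.
\end{lemma}

For $\alpha\neq2$ the first equation in \eqref{tr} reads $\Dv E+\frac{2\alpha}{2-\alpha}mE=0$. At $\alpha=2/3$ it coincides with the equation for the total enthalpy in \cite{GY}.

\begin{proof}
Since $\nabla_vv=\nabla(|v|^2/2)+\omega Jv$, equation \eqref{tan} is the same as \eqref{heq}. Adding $f\nabla f$ gives the first identity in \eqref{alg}. The second one is \eqref{rad}, and the third follows from $\di(J\nabla f)=0$. Taking the scalar product of the first identity with $v$ and with $Jz$, we get \eqref{tr}. If $\alpha\ne0$, the second identity gives $|E|\le C|v|$ almost everywhere, hence everywhere. This proves the last assertion.

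We turn to \eqref{peq}. For a Lipschitz unit tangent field $e$ on an open set, put $N(e)=\nabla_ee-e\di e$. We claim that
\begin{equation}\label{gauss}
\di N(e)=1.
\end{equation}
The claim is local. Choose spherical coordinates that are regular near the given point, and let $e_\theta$ be the unit field in the direction of the polar angle $\theta$. Define the tangent field $b_0$ by $\nabla_we_\theta=(b_0\cdot w)Je_\theta$ for all tangent vectors $w$. Write $e=\cos\vartheta\,e_\theta+\sin\vartheta\,Je_\theta$ with $\vartheta$ Lipschitz. Then $\nabla_we=(b\cdot w)Je$, where $b=b_0+\nabla\vartheta$, and so
\[
N(e)=(b\cdot e)Je-(b\cdot Je)e=Jb=N(e_\theta)+J\nabla\vartheta.
\]
The last term is divergence free, and $N(e_\theta)=-\cot\theta\,e_\theta$ has divergence $1$. This proves \eqref{gauss}.

Now take $e=v/|v|$. By \eqref{mass} and \eqref{tan},
\[
|v|^2N(e)=\nabla_vv-v\di v=fv-\nabla p.
\]
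Therefore
\begin{equation}\label{step}
\di\Big(\frac{\nabla p}{|v|^2}\Big)=\di\Big(\frac{fv}{|v|^2}\Big)-1.
\end{equation}
From \eqref{tan} we have $\Dv|v|^2=-2\Dv p-2(1-\alpha)f|v|^2$. Using also \eqref{mass} and \eqref{rad}, we find
\begin{align*}
\di\Big(\frac{fv}{|v|^2}\Big)&=\frac{\Dv f+(\alpha-2)f^2+2(1-\alpha)f^2}{|v|^2}+\frac{2f\Dv p}{|v|^4}\\
&=1+\frac{2\alpha p}{|v|^2}+\frac{2f\Dv p}{|v|^4}.
\end{align*}
Substitution into \eqref{step} gives \eqref{peq}.
\end{proof}

\section{Transport equations along streamlines}\label{sec4}

The vorticity of a Lipschitz flow is only bounded, so we need the method of characteristics in weak form. In the next lemma, $v$ is any Lipschitz vector field on $\R^2$, or on $\overline\Omega$ and tangent to $\p\Omega$, whose divergence is Lipschitz. Its flow $X_\tau$ exists for all $\tau\in\R$ and is bi-Lipschitz, with Jacobian $\exp\int_0^\tau(\di v)\circ X_s\,\dd s$.

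\begin{lemma}\label{char}
Let $G$ be open, let $c$ be Lipschitz, and let $g\in L^\infty_{\rm loc}(G)$ satisfy $\di(gv)=(c+\di v)g$ in distributions. Then, for each $\tau$,
\begin{equation}\label{charf}
g(X_\tau y)=g(y)\exp\int_0^\tau c(X_sy)\,\dd s
\end{equation}
for almost every $y$ whose orbit stays in $G$ between the times $0$ and $\tau$. If $g$ is continuous, this holds for every such $y$.
\end{lemma}

\begin{proof}
These points $y$ form an open set. Let $\phi$ be smooth with compact support in it, and define
\[
\phi_s(X_sy)=\phi(y)\exp\Big(-\int_0^s(c+\di v)(X_ty)\,\dd t\Big).
\]
For $s$ between $0$ and $\tau$, the function $\phi_s$ is Lipschitz and has compact support in $G$. It solves $\p_s\phi_s+\Dv\phi_s+(c+\di v)\phi_s=0$, so $\int g\phi_s$ does not depend on $s$. After the change of variables $X_\tau$, the equality $\int g\phi_\tau=\int g\phi$ is \eqref{charf} tested against $\phi$.
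\end{proof}

We apply this to regions in which the Bernoulli function is constant.

\begin{lemma}\label{belt}
Let $(v,f,p)$ be a Lipschitz solution of \eqref{mass}--\eqref{rad}, with $v$ tangent to $\p\Omega$. Let $G\subset\Omega$ be an open set on which $\bu\ne\mathbf0$, $E$ is constant and $\alpha E=0$. Then the function
\[
\sigma\triangleq\frac{\omega f+z\cdot Jv}{f^2+|v|^2}
\]
satisfies $\omega=\sigma f$ and $z=\sigma Jv$ in $G$, and \eqref{charf} holds with $g=\sigma$ and $c=f$.
\end{lemma}

\begin{proof}
By \eqref{alg}, $fz=\omega Jv$ and $z\cdot v=0$. Where $f\ne0$, these give $z=(\omega/f)Jv$ and $\sigma=\omega/f$. Where $f=0$ we have $v\ne0$, so $\omega=0$ and $z$ is parallel to $Jv$. In both cases $\omega=\sigma f$ and $z=\sigma Jv$. Hence
\[
\di(\sigma v)=-\di(Jz)=(\alpha-1)f\sigma=(f+\di v)\sigma,
\]
and Lemma \ref{char} applies.
\end{proof}

\section{A minimum principle for the pressure}\label{sec5}

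In this section $\Omega=\Sp$, the solution $(v,f,p)$ is Lipschitz, and $n_0$ is a point at which $p$ attains its minimum. We use the strong minimum principle in the following form \cite[Theorem 8.19]{GT}. Let $A$ be a bounded measurable matrix field, not necessarily symmetric, with $A\xi\cdot\xi\ge c_0|\xi|^2$ for some $c_0>0$, and let $\beta$ be a bounded measurable vector field. If a Lipschitz function $w$ satisfies $\di(A\nabla w)+\beta\cdot\nabla w\le0$ weakly in a connected open set, and attains its infimum there, then $w$ is constant.

\subsection{Points where the tangential velocity does not vanish}

\begin{lemma}\label{moving}
Suppose that $v(n_0)\ne0$. If $\alpha>0$, then $p(n_0)\ge0$. If $\alpha=0$, then $p$ is constant near $n_0$.
\end{lemma}

\begin{proof}
Assume that $\alpha=0$, or that $\alpha>0$ and $p(n_0)<0$. In a small disc about $n_0$, equation \eqref{peq} is uniformly elliptic with bounded coefficients, and
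\[
\di\Big(\frac{\nabla p}{|v|^2}\Big)-\frac{2f}{|v|^4}\Dv p=\frac{2\alpha p}{|v|^2}\le0.
\]
So $p$ is constant in this disc. The left-hand side is then zero, which is impossible if $\alpha p(n_0)<0$.
\end{proof}

\subsection{Radial streamlines}

A point with $v=0$ and $f\neq0$ represents a ray along which the fluid moves radially. Equation \eqref{peq} gives no information there.

\begin{lemma}\label{radial}
Suppose that $v(n_0)=0$ and $f(n_0)\ne0$. Then:
\begin{itemize}
\item[i)] $\alpha\le0$ or $\alpha\ge2$;
\item[ii)] if $\alpha=2$, then $v=0$ and $p$ is constant near $n_0$;
\item[iii)] if $\alpha=0$, then $\bu$ and $p$ are constant near $n_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Replacing $(\bu,P)$ by $(a\bu,a^2P)$ with $a=1/f(n_0)$, we may assume that $f(n_0)=1$.

i) In normal coordinates $y$ centered at $n_0$, set
\[
v_\epsilon(y)=\frac{v(\epsilon y)}{\epsilon},\qquad p_\epsilon(y)=\frac{p(\epsilon y)-p(n_0)}{\epsilon^2},\qquad|y|<\frac1\epsilon.
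\]
The fields $v_\epsilon$ vanish at $0$ and have a common Lipschitz constant. By \eqref{tan}, $|\nabla p|\le C|v|$, so $|\nabla p_\epsilon(y)|\le C|y|$. Thus every sequence $\epsilon\to0$ has a subsequence along which $(v_\epsilon,p_\epsilon)$ converges locally uniformly to some $(V,Q)$, with local weak-$*$ convergence of the gradients in $L^\infty$. The rescaled metrics converge smoothly to the Euclidean one, and $f(\epsilon y)\to1$. Hence $V$ is globally Lipschitz on $\R^2$, $V(0)=0$, $Q\ge Q(0)=0$, and
\begin{equation}\label{limit}
\di V=\alpha-2,\qquad(V\cdot\nabla)V+(1-\alpha)V+\nabla Q=0.
\end{equation}

Let $\varpi=\p_1V_2-\p_2V_1\in L^\infty(\R^2)$. Since $(V\cdot\nabla)V=\nabla(|V|^2/2)+\varpi JV$, the curl of the second equation is
\[
\di(\varpi V)=(\alpha-1)\varpi=(1+\di V)\varpi.
\]
Lemma \ref{char}, with $c=1$, gives $\|\varpi\|_{L^\infty}=\mathrm e^\tau\|\varpi\|_{L^\infty}$ for all $\tau$. So $\varpi=0$. As $\di V$ is constant, the components of $V$ are harmonic. They grow at most linearly, and therefore $V(y)=My$ with a symmetric matrix $M$. By \eqref{limit}, its eigenvalues satisfy $\ell_1+\ell_2=\alpha-2$, and
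\[
Q(y)=-\tfrac12\,y\cdot\big(M^2+(1-\alpha)M\big)y.
\]
Since $Q\ge0$, we have $\ell_i(\ell_i+1-\alpha)\le0$. In other words, each $\ell_i$ lies between $0$ and $\alpha-1$.

If $\alpha\ge1$, it follows that $\alpha-2=\ell_1+\ell_2\ge0$. If $\alpha<1$, it follows that $\alpha-2\ge2(\alpha-1)$, that is, $\alpha\le0$. This proves i).

ii) Let $\alpha=2$. In a disc about $n_0$ on which $f\ge1/2$, equation \eqref{heq} can be solved for $v$:
\[
v=A\nabla h,\qquad A=\frac{f+\omega J}{f^2+\omega^2}.
\]
The field $A$ is bounded, and $A\xi\cdot\xi=f|\xi|^2/(f^2+\omega^2)\ge c_0|\xi|^2$ because $\omega$ is bounded. By \eqref{mass}, $\di(A\nabla h)=0$. Moreover $h\ge p\ge p(n_0)=h(n_0)$. Hence $h=p(n_0)$ in the disc, which forces $v=0$ and $p=p(n_0)$ there.

iii) Let $\alpha=0$. In the proof of i) we now have $\ell_1,\ell_2\in[-1,0]$ and $\ell_1+\ell_2=-2$. So every limit is $V(y)=-y$, which means that $v(y)=-y+o(|y|)$. Choose a disc $B$ about $n_0$ on which $y\cdot v\le-|y|^2/2$ and $f\ge1/2$. Forward orbits that start in $B$ stay in $B$ and converge to $n_0$. By \eqref{tr} and Lemma \ref{char}, $E$ is constant along them, so $E$ is constant in $B$.

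Lemma \ref{belt} now applies in $B$. The function $\sigma=\omega/f$ is bounded, and \eqref{charf} gives
\[
\|\sigma\|_{L^\infty(B)}\le\mathrm e^{-\tau/2}\|\sigma\|_{L^\infty(B)}\qquad\text{for }\tau>0.
\]
Thus $\sigma=0$. By \eqref{curl}, $\bu$ is irrotational, hence harmonic, in the cone over $B$. There $|\bu|^2=2E-2P$ has an interior maximum, while $\Delta|\bu|^2=2|\grad\bu|^2$. It follows that $\bu$, and with it $P$, is constant in this cone.
\end{proof}

\section{The Bernoulli function in simply connected cones}\label{sec6}

This section is needed only for Theorem \ref{cone}. Its purpose is the following result.

\begin{theorem}\label{bern}
Under the assumptions of Theorem \ref{cone}, $E\equiv0$.
\end{theorem}

We introduce the exponents
\[
q\triangleq\frac{2-\alpha}{2\alpha},\qquad\kappa\triangleq\frac{1-\alpha}{2\alpha}.
\]
For $g\in C^1(\R)$, equations \eqref{mass}, \eqref{alg} and \eqref{tr} give
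\begin{align}
\di\big(g(E)v\big)&=2\alpha f\big(Eg'(E)-qg(E)\big),\label{g1}\\
\di\big(g(E)Jz\big)&=-2\alpha\omega\big(Eg'(E)-\kappa g(E)\big).\label{g2}
\end{align}
We fix a smooth nondecreasing function $\chi$ with $\chi(s)=0$ for $s\le1$ and $\chi(s)=1$ for $s\ge2$.

\subsection{The case $0<\alpha\le1$}

Here $q>0$ and $\kappa\ge0$. Write $s_\pm=\max\{\pm s,0\}$, and let $s_\pm^0$ denote the indicator function of $\{\pm s>0\}$. For $a\ge0$ put $g_\epsilon(s)=s_\pm^a\chi(\pm s/\epsilon)$. As $\epsilon\to0$, we have $g_\epsilon\to s_\pm^a$ and $sg_\epsilon'-ag_\epsilon\to0$ pointwise, and boundedly on bounded sets. Taking $a=q$ in \eqref{g1} and $a=\kappa$ in \eqref{g2}, we obtain
\begin{equation}\label{free}
\di(E_\pm^qv)=0,\qquad\di(E_\pm^\kappa Jz)=0
\end{equation}
in distributions on all of $\Omega$.

The field $E_\pm^qv$ is continuous and $\Omega$ is simply connected. So there is $\psi_\pm\in C^1(\overline\Omega)$ with $\nabla\psi_\pm=E_\pm^qJv$. If $\p\Omega$ is not empty, then it is connected and $\nabla\psi_\pm$ is normal to it, so we may take $\psi_\pm=0$ on $\p\Omega$. Since $E_\pm^\kappa Jz$ is bounded, $\psi_\pm$ is an admissible test function for the second equation in \eqref{free}. With \eqref{alg}, this yields
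\[
0=\int_\Omega E_\pm^\kappa Jz\cdot\nabla\psi_\pm=\int_\Omega E_\pm^{q+\kappa}\,z\cdot v=\pm2\alpha\int_\Omega E_\pm^{q+\kappa+1}.
\]
Hence $E\equiv0$.

\subsection{An interpolation inequality}

For $\alpha>1$ the exponent $\kappa$ is negative, and the second field in \eqref{free} may have sources on $\{E=0\}$. To exclude them we use the following consequence of the standard truncation estimate.

\begin{lemma}\label{interp}
For each $w\in C^2(\overline\Omega)$ there is a constant $C$ such that
\[
\int_S|\nabla w|\le C\Big(\int_Sw^2\Big)^{1/4}
\]
for all measurable $S\subset\Omega$.
\end{lemma}

\begin{proof}
For $t>0$ let $w_t=\max\{-t,\min\{w,t\}\}$. Then
\[
\int_{\{|w|\le t\}}|\nabla w|^2=\int_\Omega\nabla w_t\cdot\nabla w=\int_{\p\Omega}w_t\,\p_\nu w-\int_\Omega w_t\Delta_{\Sp}w\le Ct.
\]
Put $I=\int_Sw^2$. The set $S\cap\{2^jt<|w|\le2^{j+1}t\}$ has area at most $I/(2^jt)^2$. By the Cauchy--Schwarz inequality on each of these sets and on $\{|w|\le t\}$,
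\[
\int_S|\nabla w|\le Ct^{1/2}+C\sum_{j\ge0}(2^jt)^{1/2}\frac{I^{1/2}}{2^jt}\le C\big(t^{1/2}+I^{1/2}t^{-1/2}\big).
\]
Choose $t=I^{1/2}$, or let $t\to0$ if $I=0$.
\end{proof}

\subsection{The case $1<\alpha\le2$}

Now $q\ge0$ and $-1/4\le\kappa<0$, and the solution is of class $C^2$. The argument has three steps.

\emph{Step 1: the set where $E$ is small.} We integrate $\di(g(E)fv)$ over $\Omega$, using \eqref{g1} and $\Dv f=(1-\alpha)|v|^2+2\alpha E$. The result is
\begin{equation}\label{virial}
2\alpha\int_\Omega Eg(E)=\int_\Omega\big((\alpha-1)|v|^2+(2-\alpha)f^2\big)g(E)-2\alpha\int_\Omega f^2Eg'(E).
\end{equation}
Take $g(s)=\chi(-s/\epsilon)$ and let $\epsilon\to0$. The last integral tends to zero by dominated convergence. Thus $\int_{\{E<0\}}E\ge0$, and so $E\ge0$ in $\Omega$.

Next take $g(s)=1-\chi(s/\delta)$. Then $Eg'(E)\le0$, and \eqref{virial} gives
\[
(\alpha-1)\int_{\{E\le\delta\}}|v|^2\le4\alpha\delta\,\big|\{0<E<2\delta\}\big|=o(\delta)\qquad\text{as }\delta\to0.
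\]
Applying Lemma \ref{interp} to the three Cartesian components of $v$, we conclude that
\begin{equation}\label{small}
\int_{\{E\le\delta\}}|\omega|=o(\delta^{1/4}).
\end{equation}

\emph{Step 2: a closed streamline.} Suppose that $E\not\equiv0$. By \eqref{tr},
\[
E\circ X_\tau=E\exp\Big(2\alpha\int_0^\tau f\circ X_s\,\dd s\Big),
\]
while the Jacobian of $X_\tau$ is $\exp\big((\alpha-2)\int_0^\tau f\circ X_s\,\dd s\big)$. So the flow preserves the set $\Omega\cap\{E>0\}$, and it preserves the finite measure with density $E^q$ on this set. By Poincar\'e's recurrence theorem, some point of the set belongs to its own forward limit set. By Lemma \ref{dec} it is not a zero of $v$. On the sphere such a point is periodic, by the Poincar\'e--Bendixson theory \cite[Chapter VII]{Har}. Its orbit is a simple closed $C^1$ curve $\Gamma\subset\Omega\cap\{E>0\}$. Since $\Omega$ is simply connected, $\Gamma$ bounds a domain $D\subset\Omega$.

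\emph{Step 3: an auxiliary function.} For $0<\delta<\min_\Gamma E$ define
\[
k(\delta)\triangleq\delta^\kappa\int_{D\cap\{E\le\delta\}}\omega.
\]
The field $\max\{E,\delta\}^\kappa Jz$ is Lipschitz. Its divergence is zero on $\{E>\delta\}$ by \eqref{g2}, and equals $(1-\alpha)\delta^\kappa\omega$ almost everywhere on $\{E\le\delta\}$. The outer normal of $D$ is $\pm Jv/|v|$, with one sign along the whole of $\Gamma$. By the divergence theorem and \eqref{alg},
\[
(1-\alpha)k(\delta)=\pm\oint_\Gamma E^\kappa\,\frac{z\cdot v}{|v|}\,\dd s=\pm2\alpha\oint_\Gamma\frac{E^{\kappa+1}}{|v|}\,\dd s.
\]
So $k$ is a nonzero constant. But \eqref{small} and $\kappa\ge-1/4$ show that $k(\delta)\to0$ as $\delta\to0$. This contradiction completes the proof of Theorem \ref{bern}. \qed

\section{Proof of main theorems}\label{sec7}

\subsection{Proof of Theorem \ref{main} for $0<\alpha\le2$}

Suppose first that $p\ge0$ on $\Sp$. Multiply \eqref{rad} by $f^{2j}$, with $j$ a positive integer, and integrate. By \eqref{mass},
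\[
\alpha\int_{\Sp}f^{2j+2}\le\int_{\Sp}f^{2j}\Dv f=\frac{2-\alpha}{2j+1}\int_{\Sp}f^{2j+2}.
\]
For large $j$ this gives $f\equiv0$. Then \eqref{rad} becomes $|v|^2+2\alpha p=0$, so $v\equiv0$ and $p\equiv0$.

Suppose next that $\min p<0$, and let $K$ be the set on which the minimum is attained. By Lemma \ref{moving}, $v=0$ on $K$. By Lemma \ref{dec}, $f^2=-2p>0$ on $K$. If $0<\alpha<2$, this contradicts Lemma \ref{radial} i), and assertion i) of the theorem is proved.

If $\alpha=2$, Lemma \ref{radial} ii) shows that the nonempty closed set $K$ is open. Hence $K=\Sp$, $v\equiv0$, and $f^2=-2p$ is constant. This proves ii).

\subsection{Proof of Theorem \ref{main} for $\alpha=0$}

Let $p_0=\min p$. We first show that $\bu$ is constant if $p=p_0$ at some point where $\bu\ne\mathbf0$. This covers the case in which $\bu$ has no zeros.

Let $G$ be the component of $\{n\in\Sp:\bu(n)\ne\mathbf0\}$ that contains this point. By Lemmas \ref{moving} and \ref{radial} iii), the set $G\cap\{p=p_0\}$ is open, so $p=p_0$ in $G$. By \eqref{euler}, the Cartesian components of $\bu$ then satisfy $\Dv\bu=\mathbf0$ in $G$. The set $G$ is invariant under $X_\tau$, because $v$ does not vanish on a nonconstant orbit. So $\bu$ is constant along each orbit in $G$, by Lemma \ref{char}.

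An orbit on which $\bu=\ba\ne\mathbf0$ solves
\begin{equation}\label{line}
\frac{\dd n}{\dd\tau}=\ba-(\ba\cdot n)n.
\end{equation}
Its closure contains one of the points $\pm\ba/|\ba|$, say $n_1$. By continuity $\bu(n_1)=\ba$, so $n_1\in G$, $v(n_1)=0$ and $f(n_1)\neq0$. By Lemma \ref{radial} iii), $\bu=\ba$ in a neighborhood of $n_1$. Every orbit of $v$ that meets this neighborhood therefore carries the velocity $\ba$ and solves \eqref{line}. These orbits cover $\Sp\setminus\{-n_1\}$, and so $\bu\equiv\ba$.

Now let $\bu$ be real analytic and not identically zero. Then $p$ is real analytic, so it has finitely many critical values \cite{SS}. Choose $\delta>0$ such that none of them lies in $(p_0,p_0+\delta)$. By what was just proved, we may assume that $p_0$ is attained at a zero of $\bu$, where $E=p_0$. Since $\bu$ is analytic, there is a nearby point $n$ with $\bu(n)\ne\mathbf0$ and $E(n)<p_0+\delta$.

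Let $O$ be the closure of the orbit of $n$. It is compact and invariant, and $E$ is constant on it by \eqref{tr}. Equation \eqref{rad} reads $\Dv f=|v|^2$. Hence $f$ is not identically zero on $O$, for otherwise $\bu(n)=\mathbf0$. At a point $n_2$ where $|f|$ attains its maximum over $O$, we have $f\ne0$ and $|v|^2=\Dv f=0$. By \eqref{tan}, $n_2$ is a critical point of $p$, and $p(n_2)\le E(n_2)<p_0+\delta$. Thus $p(n_2)=p_0$ and $\bu(n_2)\ne\mathbf0$, and the first part applies. The proof of Theorem \ref{main} is complete. \qed

\subsection{Proof of Theorem \ref{cone}}

By Theorem \ref{bern}, $E\equiv0$. Hence $P=-|\bu|^2/2$ and
\begin{equation}\label{mono}
\Dv f=(1-\alpha)|v|^2.
\end{equation}
Integrating over $\Omega$ and using \eqref{mass}, we get
\begin{equation}\label{last}
(2-\alpha)\int_\Omega f^2+(\alpha-1)\int_\Omega|v|^2=0.
\end{equation}
If $1<\alpha<2$, then $\bu\equiv\mathbf0$. If $\alpha=2$, then $v\equiv0$, so $p$ is constant by \eqref{tan}, and so is $f^2=-2p$.

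If $\alpha=1$, then \eqref{last} gives $f\equiv0$, and \eqref{alg} gives $\omega Jv=0$. The continuous function $\omega$ vanishes on $\{v\ne0\}$ and in the interior of $\{v=0\}$, hence everywhere. Since $\Omega$ is simply connected, $v$ is the gradient of a harmonic function with zero Neumann data. So $v\equiv0$.

Finally let $0<\alpha<1$. We apply Lemma \ref{belt} in the invariant open set $G=\{n\in\Omega:\bu(n)\ne\mathbf0\}$, where $\sigma$ is continuous. For $n\in G$ and all $\tau\in\R$,
\begin{equation}\label{grow}
\omega(X_\tau n)=\sigma(n)\,f(X_\tau n)\exp\int_0^\tau f(X_sn)\,\dd s.
\end{equation}
By \eqref{mono}, $f(X_\tau n)$ is nondecreasing in $\tau$. It is not identically zero, since otherwise $\bu(n)=\mathbf0$. If it takes a positive value, the factor multiplying $\sigma(n)$ in \eqref{grow} is unbounded as $\tau\to+\infty$. If it takes a negative value, that factor is unbounded as $\tau\to-\infty$. Since $\omega$ is bounded, $\sigma(n)=0$.

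Thus $z=0$ in $G$. Also $z=0$ in the interior of $\{\bu=\mathbf0\}$, so $z\equiv0$ by continuity. The flow is therefore of the form \eqref{pot}. \qed

\subsection{Proof of Corollary \ref{far}}

The field $\mathbf U_\lambda(\bx)=\lambda^\alpha\mathbf U(\lambda\bx)$ solves the same equations with viscosity $\mu\lambda^{\alpha-1}$, which tends to zero in both cases. Its limit $\bu$ is divergence free and homogeneous of degree $-\alpha$. It satisfies $\int\bu\otimes\bu:\grad\phi=0$ for all divergence-free $\phi\in C_c^\infty(\R^3\setminus\{0\};\R^3)$. By de Rham's theorem, \eqref{euler} holds with some $P$, which is locally Lipschitz because $\bu$ is.

Since $\grad P$ is homogeneous of degree $-2\alpha-1$, the function $\bx\cdot\grad P+2\alpha P$ has zero gradient. After adding a constant to $P$ it vanishes, and then \eqref{hom} holds. Theorem \ref{main} i) gives $\bu\equiv\mathbf0$. \qed

\begin{thebibliography}{99}

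\bibitem{Abe} K. Abe, Existence of homogeneous Euler flows of degree $-\alpha\notin[-2,0]$, \emph{Arch. Ration. Mech. Anal.} 248 (2024).

\bibitem{CC} H. Choi and M. P. Coiculescu, Multi-sink solutions to the self-similar Euler equations, arXiv:2602.15152.

\bibitem{GY} J. Gao and H. Yuan, Stability of stationary subsonic compressible Euler flows with mass-additions in two-dimensional straight ducts, arXiv preprint, February 2022.

\bibitem{Gav} A. V. Gavrilov, A steady Euler flow with compact support, \emph{Geom. Funct. Anal.} 29 (2019), 190--197.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, Berlin, 2001.

\bibitem{HN} F. Hamel and N. Nadirashvili, A Liouville theorem for the Euler equations in the plane, \emph{Arch. Ration. Mech. Anal.} 233 (2019), 599--642.

\bibitem{Har} P. Hartman, \emph{Ordinary Differential Equations}, 2nd ed., SIAM, Philadelphia, 2002.

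\bibitem{LS} X. Luo and R. Shvydkoy, 2D homogeneous solutions to the Euler equation, \emph{Comm. Partial Differential Equations} 40 (2015), 1666--1687.

\bibitem{Ser} D. Serre, Shock reflection in gas dynamics, in: \emph{Handbook of Mathematical Fluid Dynamics}, Vol. IV, Elsevier, Amsterdam, 2007, 39--122.

\bibitem{Shv} R. Shvydkoy, Homogeneous solutions to the 3D Euler system, \emph{Trans. Amer. Math. Soc.} 370 (2018), 2517--2535.

\bibitem{SS} J. Sou\v cek and V. Sou\v cek, Morse--Sard theorem for real-analytic functions, \emph{Comment. Math. Univ. Carolinae} 13 (1972), 45--51.

\bibitem{Sve} V. \v Sver\'ak, On Landau's solutions of the Navier--Stokes equations, \emph{J. Math. Sci.} 179 (2011), 208--228.

\end{thebibliography}
\end{document}
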